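\documentclass[aps,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\head}[1]{\medskip\noindent\underline{\it #1}\hskip2mm}
\newcommand{\claim}[1]{\smallskip\noindent{\bf #1.}\ }
\newcommand{\pf}{\smallskip\noindent{\it Proof.}\ }
\newcommand{\la}{\lessapprox}

\begin{document}

\title{Turbulent Laplacian growth by strikes is nearly one-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hastings--Levitov model of growth by one-dimensional strikes is studied
in its original form, with no regularization and any fixed size parameter.
We prove that, almost surely, the radius after $n$ steps is at most
$n^{1+2/\alpha+o(1)}$ for $\alpha>1$ and at least $n^{1-6/\alpha-o(1)}$ for
$\alpha>6$. The growth exponent therefore tends to $1$ at large $\alpha$,
whereas circular growth has exponent $1/\alpha$. The fractal dimension,
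measured by the total length of the cluster, also tends to $1$. The main
tool is a deterministic inequality showing that the tips of the strikes
cannot all be screened.
\end{abstract}

\maketitle

The first question about a Laplacian cluster is how its radius depends on
the number of particles. For lattice DLA and dielectric breakdown there are
rigorous upper bounds \cite{Kesten,LS}. Lower bounds have proved much harder
(see \cite{DJ}). Hastings and Levitov \cite{HL} recast such problems as
random compositions of conformal maps, with a feedback exponent $\alpha$.
Their simulations showed stable growth with radius $n^{1/\alpha}$ for
$\alpha<1$, and turbulent growth with a larger exponent for $\alpha>1$. When
the particles are slits, or strikes, they found that the turbulent cluster is
dominated by long chains.

Rigorous work has dealt with $\alpha=0$, where the maps are independent
\cite{RZ,NT}, and with regularized models, where the field is smoothed or
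measured away from the boundary \cite{RZ,JST,NST}. Disk limits are known for
all $\alpha\ge0$ under strong regularization \cite{JST}, and for $\alpha\le1$
under weak regularization \cite{NST}. The closest result to ours is that of
Sola, Turner and Viklund \cite{STV}, which follows a physical argument of
Hastings \cite{Hastings}. They bias the attachment angle so strongly that
every particle lands on its predecessor, and obtain a single slit in the
small-particle limit. They remark that the model of \cite{HL} also looks
one-dimensional in simulations at large $\alpha$, but seems harder to treat.

In that model the angles are uniform, so side branches and split tips keep
appearing. A run of them might hide every sharp tip and stall the growth. We
show that this would take more strikes than the process supplies. The result
is a pair of almost sure bounds on the growth exponent of the unregularized
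model, which meet as $\alpha\to\infty$. We know of no earlier determination
of this limit.

\head{The model and the result:}
Let $\Delta=\{|z|>1\}$. The strike map $f_\lambda$ of \cite{HL} takes $\Delta$
onto $\Delta$ minus a radial slit based at $1$. It is determined by
\be\label{J}
J(f_\lambda(z))=(1+\lambda)J(z),\qquad J(z)=(z+1)^2/z .
\ee
Put $f_{\lambda,\theta}(z)=e^{i\theta}f_\lambda(e^{-i\theta}z)$. Starting
from the identity, the growth rule is
\[
F_n=F_{n-1}\circ f_{\lambda_n,\theta_n},\qquad
\lambda_n=\lambda_0|F_{n-1}'(e^{i\theta_n})|^{-\alpha},
\]
with independent uniform $\theta_n$. (Many later papers apply this rule to
$\log(1+\lambda_n)$. We keep the original one.) Multiplying all maps by
$R_0=\lambda_0^{-1/\alpha}$, we may take $F_0(z)=R_0z$ and
\[
\lambda_n=y_n^\alpha,\quad y_n=E_{n-1}(\theta_n),\quad
E_n(\theta)=|F_n'(e^{i\theta})|^{-1}.
\]
We call $E_n$ the field, $y_n$ the {\it level} of strike $n$, and
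$s_n=2\sqrt{\lambda_n}$ its {\it size}. The radius is
\[
R_n=F_n'(\infty)=R_{n-1}(1+\lambda_n),
\]
and the diameter of the cluster lies between $2R_n$ and $4R_n$. Let $L_n$ be
the total Euclidean length of the first $n$ strikes in the cluster.

\claim{Theorem}{\it Let $\lambda_0>0$. If $\alpha>1$, then almost surely
\be\label{upper}
\limsup_{n\to\infty}\frac{\log R_n}{\log n}\le1+\frac2\alpha .
\ee
If $\alpha>6$, then almost surely}
\begin{align}
\liminf_{n\to\infty}\frac{\log R_n}{\log n}&\ge1-\frac6\alpha ,\label{lower}\\
\limsup_{n\to\infty}\frac{\log L_n}{\log R_n}&\le1+\frac8{\alpha-6}.\label{dim}
\end{align}

Throughout, $\alpha>1$. Constants, including those in $\lesssim$ and
$\asymp$, may depend on $\alpha$ and $\lambda_0$. We consider times up to
$N$, a large power of $2$. An event holds {\it with high probability}
(w.h.p.) if its failure probability is bounded by a negative power of $N$.
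We write $X\la B$ if, for every $\varepsilon>0$, w.h.p.\
$X\le N^\varepsilon B$. Such bounds survive unions over $(\log N)^C$ dyadic
parameters, and by Borel--Cantelli they hold almost surely for all large $N$.

We often pass between a sum of adapted variables $\chi_n\ge0$ and the sum of
their conditional means $\hat\chi_n$. For deterministic $B$,
\be\label{rule}
\textstyle\sum\hat\chi_n\la B\ \Longrightarrow\ \sum\chi_n\la B ,
\ee
and the converse holds if $\chi_n\le1\le B$. For both, stop when the sum in
the hypothesis passes $N^\varepsilon B$ and use Markov's inequality.

\head{Mapping of one strike:}
Take $\theta=0$ and $f=f_\lambda$. The map $T(z)=i(z-1)/(z+1)$ sends $\Delta$
to the upper half-plane, and $1+T^2=4/J$. With $Z=T(z)$, Eq.~(\ref{J}) becomes
\be\label{G}
T(f(z))=G/\sqrt{1+\lambda},\qquad G=\sqrt{Z^2-\lambda}.
\ee
The strike moves a boundary point $x$ to $\tilde x=f^{-1}(x)$. Write
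$X=T(x)$, $\tilde X=T(\tilde x)$ and $\xi=\sqrt{1+\lambda}\,X$. Then
$\tilde X^2=\xi^2+\lambda$, and $\tilde X$ has the sign of $X$.
Differentiating, with $d=|x-1|$ and $s=2\sqrt\lambda$, we get
\be\label{m}
m=\Big|\frac{d\tilde x}{dx}\Big|=\frac X{\tilde X}
=\frac d{\sqrt{d^2+s^2}}\le\frac1{\sqrt{1+\lambda}} .
\ee
We follow boundary points through these moves. Each strike multiplies both
arc length and field by $m$. The product of these factors since a point was
created is its {\it screening factor}.

For two boundary points $x,x'$ followed in this way,
\be\label{two}
R_n^2\,E_n(x)E_n(x')\,|x-x'|^2\ \text{ is nonincreasing.}
\ee
To see this, use $|x-x'|^2=4(X-X')^2/[(1+X^2)(1+X'^2)]$ and set
$|\xi|=\sqrt\lambda\sinh u$, $|\xi'|=\sqrt\lambda\sinh u'$. One strike
multiplies the quantity in (\ref{two}) by
\[
\tanh u\,\tanh u'\,\Big(\tanh\frac{u+u'}2\Big)^{\pm2},
\]
with the plus sign if $XX'>0$. This is at most $1$, because $\log\tanh$ is
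negative and concave.

Away from the boundary we use
\[
K_n(z)=(1-|z|^{-2})/|F_n'(z)| .
\]
For any univalent $F$ on $\Delta$ fixing $\infty$, the classical distortion
theorem bounds $|F'(z)/F'(\infty)|$ between $(1-|z|^{-2})^{\pm1}$, and
Goluzin's inequality gives ${\rm Re}\,(zF''/F')\le2/(|z|^2-1)$
\cite{Goluzin}. Hence
\be\label{K}
(1-|z|^{-2})^2\le R_nK_n(z)\le1 ,
\ee
and $K_n(re^{i\theta})$ is nondecreasing in $r$.

At time $j$, strike $j$ occupies the arc $A_j$ of angles $\theta_j+\phi$ with
$\sin^2(\phi/2)<\lambda_j/(1+\lambda_j)$. Let $b_j$ be the smaller of $\pi/2$
and half the length of $A_j$. The slit of $f_{\lambda_j}$ ends at $r_j$,
where $r_j+1/r_j=2+4\lambda_j$. Thus
$b_j\asymp1-r_j^{-2}\asymp\min(1,s_j)$. Differentiating (\ref{J}) and using
the monotonicity of $K_{j-1}$, we find on $A_j$
\be\label{birth}
E_j(\theta_j+\phi)\le\frac{k_j}{2|\sin\phi|},\qquad
k_j=\frac{K_{j-1}(r_je^{i\theta_j})}{1+\lambda_j},
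\ee
with asymptotic equality as $\phi\to0$.

Let $x_j(n)$ be the position on the circle, at time $n$, of the tip
$\phi=0$, and let $\mu_j(n)$ be its screening factor. The {\it weight} of
the tip is
\[
k_j(n)=k_j\,\mu_j(n)^2=\frac2{|F_n''(x_j(n))|}
=\lim_{r\downarrow1}K_n(rx_j(n)).
\]
Weights of this kind are the $\beta$-numbers of Carleson and Makarov
\cite{CM}. Put $d_j(n)=|e^{i\theta_{n+1}}-x_j(n)|$.

\claim{Lemma 1}{\it Let $b\le b_j$, and suppose that
\be\label{prot}
\sum_{i=j}^{n-1}\min\Big(1,\frac{b\,\mu_j(i)}{d_j(i)}\Big)<\frac1{20}.
\ee
Then no strike up to time $n$ has landed on the part $|\phi|\le b$ of $A_j$,
and the screening factors on this part are within a factor $2$ of
$\mu_j(n)$.}

\pf If this holds at time $i$, the part lies within $2b\mu_j(i)$ of the tip.
It is then at distance at least $0.9\,d_j(i)$ from the next strike. By
(\ref{m}), $|\partial_d\log m|\le1/d$. So that strike changes the logarithm
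of the ratio of screening factors by at most $3b\mu_j(i)/d_j(i)$. These
changes add up to less than $\log2$. \hfill$\square$

\head{The field on the boundary:}
By (\ref{birth}), the part of $A_j$ where $E_j>y$ has measure
$\lesssim k_j/y$. By (\ref{m}), lengths and fields on it are afterwards
multiplied by at most $(R_j/R_n)^{1/2}$. Treating the initial circle in the
same way, we obtain
\be\label{tail}
|\{E_n>y\}|\lesssim\frac{W_n}{R_ny},\qquad W_n=1+\sum_{j=1}^nR_jk_j .
\ee
Here $R_jk_j\le1$, so $W_n\le n+1$. Since $\alpha>1$, it also follows that
\be\label{mean}
\mathbb E\big[\min(1,\lambda_{n+1})\mid F_n\big]\lesssim W_n/R_n .
\ee
By (\ref{tail}), w.h.p.\ all levels are at most $N^3$. By (\ref{mean}),
w.h.p.\ the radius changes by a bounded factor after passing $N^3$. Hence
$R_N\le N^C$ w.h.p. A strike of level above $1$ doubles the radius, so there
are $\la1$ such strikes.

Let $M_n(\theta)=\sup_{r>1}|F_n'(re^{i\theta})|^{-1}$. Then $M_n\ge E_n$ and
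$M_n\ge1/R_n$, and (\ref{birth}) gives
\be\label{kM}
R_jk_j\lesssim R_{j-1}\,b_j\,M_{j-1}(\theta_j).
\ee
The function $F_n'$ has only finitely many zeros and singularities on the
circle, all of power type. So $\log|F_n'|$ is the Poisson integral of its
boundary values, and the weak maximal inequality gives
$|\{M_n>ey\}|\lesssim\int\log^+(E_n/y)\,d\theta$. We estimate this integral
by (\ref{tail}), first at all levels and then only at levels above $N^3$:
\begin{align}
|\{M_n>ey\}|&\lesssim W_n/(R_ny),\label{M1}\\
|\{M_n>ey\}|&\lesssim|\{E_n>y\}|\log N+N^{-2}.\label{M2}
\end{align}
In (\ref{M2}), and in all counts below, $y$ exceeds a fixed negative power
of $N$. Taking $y=1$ and using the converse of (\ref{rule}), we get
\be\label{H}
\sum_{n<N}H_n\la1,\qquad H_n=|\{M_n>e\}| .
\ee

\head{The tips cannot all be screened.}
The next lemma is deterministic. It holds for any sequence of strikes, none
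of which lands exactly on a tip.

\claim{Lemma 2}{\it Fix $n_0\ge1$. There are masses $w_j(n)\ge0$,
$n_0\le j\le n$, depending only on the first $n$ strikes, such that
$w_j(n)=w_j(j)\mu_j(n)$ and
\begin{gather}
w_j(n)\le R_n\sqrt{k_j(n)},\label{w1}\\
\tfrac14R_{n_0}\sqrt{k_{n_0}}\le\sum_jw_j(n)\le\sqrt{R_n},\label{w2}\\
w_{n+1}(n+1)\le\sum_j
\frac{\sqrt{1+\lambda_{n+1}}\;s_{n+1}^2}{d_j(n)^2+s_{n+1}^2}\,w_j(n).\label{w3}
\end{gather}
In particular,
$\sum_j\sqrt{k_j(n)}\ge R_{n_0}\sqrt{k_{n_0}}/(4R_n)$.}

\pf Choose a point $a$ of the cluster at time $n_0$ at distance at least
$R_{n_0}$ from the newest tip. Set
\[
V_n(z)=\frac{|F_n(z)-a|}{\sqrt{(|z|^2-1)|F_n'(z)|}},\quad
p(z,x)=\frac{|z|^2-1}{|z-x|^2}.
\]
We construct masses whose sum never decreases and which satisfy
\be\label{inv}
\sum_jw_j(n)\,p(z,x_j(n))\le V_n(z),\qquad z\in\Delta .
\ee
As $z$ tends radially to $x=x_j(n)$, the ratio $V_n(z)/p(z,x)$ tends to
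$\frac14|F_n(x)-a|\sqrt{k_j(n)}$. So (\ref{inv}) implies (\ref{w1}). At
$z=\infty$ it gives the upper bound in (\ref{w2}).

At time $n_0$, give the newest tip $x$ the mass
$\frac14|F_{n_0}(x)-a|\sqrt{k_{n_0}}$. By Koebe's distortion theorem for
$1/(F_{n_0}-a)$, the function $\log V_{n_0}$ is $1$-Lipschitz in the
hyperbolic metric $2|dz|/(|z|^2-1)$. Thus
$V_{n_0}(z)\ge V_{n_0}(z')e^{-{\rm dist}(z,z')}$. As $z'\to x$ radially,
$p(z',x)e^{-{\rm dist}(z,z')}\to p(z,x)$, and (\ref{inv}) follows.

For the inductive step, rotate the next strike $f$ to $\theta=0$. Then
$V_{n+1}(z)=\delta^{-1/2}V_n(f(z))$, where, in the notation of (\ref{G}),
\[
\delta=\frac{(|z|^2-1)|f'(z)|}{|f(z)|^2-1}
=\frac{|Z|\,{\rm Im}\,Z}{|G|\,{\rm Im}\,G}\le1
\]
by the Schwarz--Pick lemma. Put $m_0=\xi/\tilde X\in(0,1]$ and
$g=(G+m_0Z)/(1+m_0)$. From $G^2=Z^2-\lambda$ and
$\lambda=(1-m_0^2)\tilde X^2$ one checks that
\[
\frac1{G-\xi}=\frac{m_0}{Z-\tilde X}+\frac{1-m_0}g .
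\]
Take imaginary parts and use $p(z,x)=(1+X^2)\,{\rm Im}\,Z/|Z-X|^2$. This gives
\be\label{clark}
p(f(z),x)=m\,p(z,\tilde x)+t\,\frac{{\rm Im}\,g}{|g|^2},
\ee
where $t=\sqrt{1+\lambda}\,(1+X^2)(1-m_0)$. (The case $x=-1$ follows by
continuity.) Equation (\ref{clark}) is the Aleksandrov--Clark decomposition
\cite{CMR} for the slit map, and its last term is the Poisson integral of a
density spread along the new strike.

We now move that density to the new tip. We claim that
\be\label{disk}
\frac{{\rm Im}\,g}{|g|^2}\ge\delta^{1/2}\,\frac{{\rm Im}\,Z}{|Z|^2}
=\delta^{1/2}p(z,1).
\ee
The points $g$ satisfying (\ref{disk}) form a disk, and our $g$ lies on the
segment from $Z$ to $G$. It is enough to check the two ends. At $Z$ the claim
is $\delta\le1$. At $G$ it reduces to
${\rm Im}\,G/|G|\ge{\rm Im}\,Z/|Z|$. This holds because the argument of
$G^2=Z^2-\lambda$ is closer to $\pi$ than that of $Z^2$. Therefore
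\[
m\,p(z,\tilde x)+t\,p(z,1)\le\delta^{-1/2}p(f(z),x).
\]

So (\ref{inv}) is preserved if every old tip keeps $m$ times its mass and
gives $t$ times its mass to the new tip. At $z=\infty$ we have $Z=i$ and
$|g|\ge1$, so (\ref{clark}) gives $m+t\ge1$. Hence the total mass does not
decrease. Finally, $1-m_0\le\lambda/\tilde X^2$ gives
$t\le\sqrt{1+\lambda}\,s^2/(d^2+s^2)$, which is (\ref{w3}). \hfill$\square$

\head{The total weight of the tips.}
Heavy tips produce large strikes, and large strikes are few. This bounds
$S_n=\sum_{j\le n}k_j(n)$.

\claim{Lemma 3}{\it $\sum_{n<N}S_n\la1$.}

\pf By monotonicity, $K_n\ge k_j(n)$ on the ray through $x_j(n)$. So
$|F_n'|^{-1}\ge A/2$ at height $k_j(n)/A$ on this ray. Take $A$ to be a large
constant. Koebe's theorem then shows that $M_n>e$ on an arc of radius
$\gtrsim k_j(n)$ about $x_j(n)$. In particular, $k_j(n)\lesssim H_n$.

Call tip $j$ {\it free} at time $n$ if $M_{j-1}(\theta_j)\le e$ and
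\[
\sum_{i=j}^{n-1}\min\big(1,c\,k_j(i)/d_j(i)\big)<1/20 .
\]
The constant $c$ is chosen, using (\ref{kM}), so that the first condition
implies $ck_j\le b_j$. For a free tip, Lemma~1 applies with
$b=ck_j\mu_j(n)$. The arc of radius $ck_j(n)/2$ about $x_j(n)$ therefore
belongs to strike $j$. These arcs are disjoint for different free tips, so
\be\label{free}
\sum_{j\ {\rm free}}k_j(n)\lesssim H_n .
\ee

By (\ref{rule}) and (\ref{H}), the first condition fails for $\la1$ tips. The
number of further tips that lose their freedom is at most
\[
20\sum_{i<N}\ \sum_{j\ {\rm free\ at}\ i}\min\big(1,c\,k_j(i)/d_j(i)\big).
\]
For any $\rho>0$, the conditional mean of $\min(1,\rho/d_j(i))$ is
$\lesssim\rho\log(2+1/\rho)$. By (\ref{free}), the conditional means of the
terms above add up to $\lesssim1+\log N\sum_iH_i$. Thus only $\la1$ tips are
ever not free. Each has weight $\lesssim H_n$, and the lemma follows from
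(\ref{free}) and (\ref{H}). \hfill$\square$

\head{Counting the strikes.}
The body of a strike may stay exposed after its tip is screened, so tips
alone do not control the field. We therefore cut the boundary into pieces.

From each $A_j$ remove the $N^{-4}$-neighborhoods of its tip and its two
ends. W.h.p.\ no strike lands on the removed parts. Cut the rest into
$O(\log N)$ arcs $I$, each no longer than its distance from those three
points, and cut also at $|\phi|=\pi/2$. The initial circle is one more
piece. We write $|I|$ for the length of $I$ at its creation.

\claim{Lemma 4}{\it Each piece has a starting time $\tau$, before which no
strike lands on it, and numbers $\ell,\rho$ with $R_\tau\ell\rho\lesssim1$.
At time $\tau$ the field on the piece is at most $\ell$, and its screening
factors are $\asymp\rho/|I|$. Moreover,}
\be\label{ell}
\sum_{I:\ \tau<N}\ell\ \la\ 1 .
\ee

\pf For the initial circle take $\tau=0$, $\rho=|I|$, $\ell=1/R_0$. Pieces
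with $|\phi|\ge\pi/2$ occur only on the $\la1$ strikes with $\lambda_j>1$.
For these take $\tau=j$, $\rho=|I|$, and let $\ell$ be the maximum over $I$ of
the bound in (\ref{birth}). On such a piece
$|\sin\phi|\gtrsim\max(|I|,\lambda_j^{-1/2})$. Hence $\ell\rho\lesssim1/R_j$
and $\ell\lesssim1$.

Any other piece of $A_j$ lies in $b/4\le|\phi|\le b$ for some
$b=2^{-i}b_j\ge N^{-4}$. Let $\tau$ be the last $n$ for which (\ref{prot})
holds. Put $\rho=|I|\mu_j(\tau)$ and $\ell=Ck_j\mu_j(\tau)/b$. Lemma~1 and
(\ref{birth}) give all the claims except (\ref{ell}).

If $\tau<N$, the sum in (\ref{prot}) taken up to $i=\tau$ is at least $1/20$.
Since $\mu_j$ decreases,
\[
\ell\lesssim\sum_{i=j}^{\tau}\frac{k_j\mu_j(i)}b\,
\min\Big(1,\frac{b\mu_j(i)}{d_j(i)}\Big).
\]
The conditional mean of the $i$th term is
\[
\lesssim k_j(i)\log\Big(2+\frac1{b\mu_j(i)}\Big)\lesssim k_j(i)\log N+N^{-7}.
\]
Sum over all pieces, and apply Lemma~3 and (\ref{rule}). \hfill$\square$

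\smallskip
Suppose strike $n$ lands on the piece $I$, at a point with screening factor
$\mu$. Put $\omega_n=\mu|I|$. Call the strike {\it smooth} if
$s_n\le c_0\omega_n$, where $c_0$ is a small constant, and {\it rough}
otherwise.

\claim{Lemma 5}{\it We have $\max_{n\le N}y_n\la1$. For $y\le1$ and
$R\ge R_0$,
\begin{gather}
\#\{n\le N:y_n\ge y,\ R_{n-1}\ge R\}
\la\frac1y+\frac1{R\,y^{2+\alpha/2}},\label{count}\\
\#\{n\le N:y_n\ge y,\ n\ \text{rough}\}\la y^{-2}.\label{rough}
\end{gather}
The bound (\ref{count}) also holds with $M_{n-1}(\theta_n)$ in place of $y_n$.}

\pf The first claim follows from (\ref{ell}). For the others it suffices to
count levels in a dyadic range $[y,2y)$. Such strikes have size
$\asymp s=2y^{\alpha/2}$, and at least $s$. They land only on pieces with
$\ell\ge y$.

Fix such a piece and put $R'=\max(R,R_\tau)$. At time $\tau$, divide the
piece into arcs of length at most $R'ys/(R_\tau\ell)$. In one arc, let $x'$
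be the landing point of the last strike being counted, and $x$ that of an
earlier one. Just before the earlier strike, the field is at least $y$ at
both points and the radius is at least $R'$. By (\ref{two}), their distance
is then at most $s$. By (\ref{m}), that strike multiplies the field at $x'$
by at most $2^{-1/2}$. So the arc receives at most $1+2\log_2(\ell/y)$ of
the strikes being counted. The whole piece receives
\be\label{piece}
\lesssim\Big(1+\frac{R_\tau\ell\rho}{R'ys}\Big)\log N .
\ee
By (\ref{ell}), there are $\la1/y$ pieces with $\ell\ge y$. Since
$R_\tau\ell\rho\lesssim1$, this proves (\ref{count}). The version with $M$
follows from (\ref{M2}) and both directions of (\ref{rule}).

Between time $\tau$ and the strike, the field at the landing point falls by a
factor of at most $\ell/y$. Hence $\omega_n\gtrsim\rho y/\ell$. A piece that
carries a rough strike thus has $\rho\lesssim s\ell/y$. With $R=R_0$, the
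bound (\ref{piece}) is then $\lesssim(\ell/y)^2\log N$, and (\ref{rough})
follows from (\ref{ell}). \hfill$\square$

\claim{Lemma 6}{\it A smooth strike has $k_n\gtrsim y_ns_n$ and length
$\lesssim s_n/y_n$. Every strike that lands on a piece has length
$\lesssim R_n\log(2+1/\omega_n)$.}

\pf Let the landing point be $u\in I$, created at time $j$. Reflecting in the
line of the $j$th slit extends $f_{\lambda_j,\theta_j}$, and hence $F_j$,
univalently to a disk of radius $\gtrsim|I|$ about $u$. By Koebe's theorem,
$|F_j'|\asymp|F_j'(u)|$ on a smaller concentric disk of comparable radius.
For the initial circle this is trivial. By (\ref{K}) it follows that
$|I||F_j'(u)|\lesssim R_j$.

Write $F_{n-1}=F_j\circ\Phi$, so that $\Phi(e^{i\theta_n})=u$ and
$|\Phi'(e^{i\theta_n})|=1/\mu$. Let $z=(1+h)e^{i\theta_n}$. Julia's lemma
\cite{Pom} gives
\[
\frac{|\Phi(z)-u|^2}{|\Phi(z)|^2-1}\le\frac h{2\mu}.
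\]
For $h\le\mu$ this yields $|\Phi(z)-u|\lesssim h/\mu$, and then
$|\Phi'(z)|\lesssim1/\mu$ by Schwarz--Pick. Consequently
\be\label{julia}
|F_{n-1}'(z)|\lesssim|F_j'(u)|/\mu=1/y_n\quad\text{for }h\le c\,\omega_n .
\ee
If $c_0$ is small, this range covers the whole of a smooth strike, which
proves the first two claims. For any strike, the range in (\ref{julia})
contributes $\lesssim\omega_n/y_n=|I||F_j'(u)|\lesssim R_n$ to the length. On
the rest, integrate $|F_{n-1}'(z)|\le R_{n-1}/(1-|z|^{-2})$ up to
$|z|=r_n\lesssim1+\lambda_n$. \hfill$\square$

\head{Scaling laws.}
We now prove the theorem, beginning with (\ref{upper}). The first step is
\be\label{W}
W_N\la N^{2/\alpha}.
\ee
Write $M=M_{j-1}(\theta_j)$. By (\ref{kM}) and $s_j\le2M^{\alpha/2}$,
\[
R_jk_j\lesssim\min(1,R_{j-1}M^{1+\alpha/2}).
\]
By Lemma~5, the strikes with $M\asymp y\le1$ and $R_{j-1}\asymp R$ contribute
$\la1/y$ to $W_N$, and those with $M\ge1$ contribute $\la1$. So the strikes
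with $M\ge y_*=N^{-2/\alpha}$ contribute $\la N^{2/\alpha}$ in all. By
(\ref{M1}), the conditional mean of the remaining contribution at step $n+1$
is
\[
\lesssim R_n\int_0^{y_*}y^{\alpha/2}\,|\{M_n>y\}|\,dy\lesssim W_n/N .
\]
Stop when the first contribution passes $N^{2/\alpha+\varepsilon}$. By
Gronwall's inequality, the stopped $W_N$ has mean
$\lesssim N^{2/\alpha+\varepsilon}$. This proves (\ref{W}).

By (\ref{mean}) and (\ref{W}), once the radius has passed
$N^{1+2/\alpha+\varepsilon}$ it w.h.p.\ grows by at most a bounded factor up
to time $N$. The strike that passes this value has $\lambda_n\la1$, by
Lemma~5. Hence $R_N\la N^{1+2/\alpha}$. Since $R_n$ is increasing, this gives
(\ref{upper}).

\smallskip
Next let $\alpha>6$. Fix a small $\eta>0$ and put
$y=N^{-2(1+\eta)/\alpha}$. To prove (\ref{lower}) it suffices to show that,
w.h.p.,
\be\label{goal}
R_N\ge N^{1-6\eta}y^3 .
\ee
For $R=2^iR_0$, call the set of times $n<N$ with $R\le R_n<2R$ a
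{\it phase}. If (\ref{goal}) fails, some phase with $R\le N^{1-6\eta}y^3$
contains $\gtrsim N/\log N$ times. We show that w.h.p.\ none does. For
$R<4R_0$ this follows from Lemma~5, because $M_n\ge1/R_n$ everywhere. So let
$R\ge4R_0$.

We first find a heavy tip. Levels below $1/N$ contribute at most
$N^{1-\alpha}$ to $\sum\lambda_n$. By (\ref{count}), levels $\asymp v$, with
$1/N\le v\le1$, contribute $\la v^{\alpha/2-2}$. So w.h.p.\ the strikes of
level below $N^{-\eta/\alpha}$ have $\sum\lambda_n=o(1)$, and they alone
cannot carry the radius from below $R/2$ up to $R$. Let $n_0$ be the first
time with $y_{n_0}\ge N^{-\eta/\alpha}$ and $R_{n_0}\ge R/2$. This stopping
time occurs no later than the start of the phase. By (\ref{K}) and
(\ref{birth}), $k_{n_0}\gtrsim N^{-\eta}/R_{n_0}$.

Apply Lemma~2 from time $n_0$. Throughout the phase the total mass is
$\gtrsim N^{-\eta/2}\sqrt R$. The ratio
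\[
q_j=\frac{w_j(n)}{R\sqrt{k_j(n)}}
\]
does not depend on $n$, and $q_j\le2$ by (\ref{w1}). Let $\sigma\le1$. By
(\ref{w2}) and (\ref{w3}), the mass given in one step to a new strike of size
at most $\sigma$ has conditional mean $\lesssim\sigma\sqrt R$. Summing over
$j>n_0$ with $R_j<2R$, we get
\be\label{flow}
\sum_{j:\ s_j\le\sigma}w_j(j)\la N\sigma\sqrt R .
\ee
In particular, the strikes $j>n_0$ of size below $N^{-1-\eta}$ carry mass
$\la N^{-\eta}\sqrt R$. This is negligible, and we discard them. Those that
remain have level $\gtrsim y$.

We estimate $Q=\sum q_j^2$ over the remaining tips, in three groups. Put
$\sigma_0=N^{-4\eta}y/R$.

\smallskip\noindent
a) The strike $n_0$ and the strikes of size at least $\sigma_0$. By
(\ref{count}), their number is
\[
\la y^{-1}+y^{-2}/(R\sigma_0)\lesssim N^{4\eta}y^{-3}.
\]

\noindent
b) The rough strikes. By (\ref{rough}), their number is $\la y^{-2}$.

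\smallskip\noindent
c) The smooth strikes of size below $\sigma_0$. If $s_j\asymp\sigma$, Lemma~6
gives $q_j^2\le2q_j\lesssim w_j(j)/(R\sqrt{y\sigma})$. By (\ref{flow}),
summed over dyadic $\sigma\lesssim\sigma_0$, these contribute
\[
\la N\sqrt{\sigma_0/(Ry)}=N^{1-2\eta}/R .
\]

Since $R\le N^{1-6\eta}y^3$, the three groups together give
$Q\la N^{1-2\eta}/R$. At each time $n$ of the phase, the Cauchy--Schwarz
inequality yields
\[
N^{-\eta/2}\sqrt R\lesssim R\sum q_j\sqrt{k_j(n)}\le R\sqrt{Q\,S_n}.
\]
Thus w.h.p.\ $S_n\ge N^{-1+\eta/2}$ throughout the phase. By Lemma~3, the
phase contains $\la N^{1-\eta/2}$ times. This proves (\ref{goal}), and
letting $\eta\to0$ gives (\ref{lower}).

\smallskip
It remains to bound the length. At any time, the points of a piece $I$ whose
screening factor is below $\sigma/|I|$ occupy measure $\lesssim\sigma$. There
are $O(N\log N)$ pieces and $N$ steps, so w.h.p.\ every
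$\omega_n\ge N^{-2-\varepsilon}$. Rough strikes then have level
$\gtrsim N^{-(4+2\varepsilon)/\alpha}$. By (\ref{rough}), there are
$\la N^{8/\alpha}$ of them. By Lemma~6, each rough strike up to time $n$ has
length $\lesssim R_n\log N$, and each smooth strike has length
$\lesssim y_j^{\alpha/2-1}\lesssim1$. Hence, simultaneously for all $n\le N$,
\[
L_n\la N+R_nN^{8/\alpha}.
\]
For $N/2\le n\le N$, Eq.~(\ref{lower}) gives
$N\le R_n^{\alpha/(\alpha-6)+o(1)}$. This proves (\ref{dim}).

\medskip
To summarize, the growth exponent of the unregularized strike model lies
between $1-6/\alpha$ and $1+2/\alpha$, so it tends to $1$ at large $\alpha$.
For $\alpha>7$ this proves the excess over $1/\alpha$ observed in \cite{HL}.
Since $L_n\ge2R_n-2R_0$, the dimension of the cluster lies between $1$ and
$1+8/(\alpha-6)$, and it is below $2$ for $\alpha>14$. We have not determined
the exponent at a fixed $\alpha$, nor a limit shape. The proof relies on the
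zero of $F_n'$ at each tip, and it does not apply to the bump models.

\begin{thebibliography}{99}
\bibitem{Kesten} H.~Kesten, Stochastic Process. Appl. {\bf 25}, 165 (1987).
\bibitem{LS} I.~Losev and S.~Smirnov, {\sl How long are the arms in DBM?},
Commun. Math. Phys. (2025).
\bibitem{DJ} A.~Dembo and M.~Junge, {\sl Diffusion-limited aggregation:
Boundary, vacancies and shape exclusion}, arXiv:2610.37625.
\bibitem{HL} M.~B.~Hastings and L.~S.~Levitov, Physica D {\bf 116}, 244 (1998).
\bibitem{RZ} S.~Rohde and M.~Zinsmeister, Topology Appl. {\bf 152}, 26 (2005).
\bibitem{NT} J.~Norris and A.~Turner, Commun. Math. Phys. {\bf 316}, 809 (2012).
\bibitem{JST} F.~Johansson Viklund, A.~Sola, and A.~Turner, Commun. Math.
Phys. {\bf 334}, 331 (2015).
\bibitem{NST} J.~Norris, V.~Silvestri, and A.~Turner, {\sl Stability of
regularized Hastings--Levitov aggregation in the subcritical regime},
arXiv:2105.09185.
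\bibitem{STV} A.~Sola, A.~Turner, and F.~Viklund, Commun. Math. Phys.
{\bf 371}, 285 (2019); arXiv:1804.08462, Sec.~1.2.
\bibitem{Hastings} M.~B.~Hastings, Phys. Rev. Lett. {\bf 87}, 175502 (2001).
\bibitem{Goluzin} G.~M.~Goluzin, {\sl Geometric Theory of Functions of a
Complex Variable} (AMS, Providence, 1969), Ch.~IV; see also N.~Abuzyarova and
H.~Hedenmalm, arXiv:math/0406347, Eq.~(1.3).
\bibitem{CM} L.~Carleson and N.~Makarov, Ark. Mat. {\bf 32}, 33 (1994);
J. Anal. Math. {\bf 87}, 103 (2002).
\bibitem{CMR} J.~A.~Cima, A.~L.~Matheson, and W.~T.~Ross, {\sl The Cauchy
Transform} (AMS, Providence, 2006).
\bibitem{Pom} Ch.~Pommerenke, {\sl Boundary Behaviour of Conformal Maps}
(Springer, Berlin, 1992).
\end{thebibliography}

\end{document}
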